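# Sharp conditions for the $L^p$ boundedness of Schrödinger wave operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** In three dimensions we prove that the wave operators of $-\Delta+V$ are bounded on every $L^p$, $1\le p\le\infty$, for large potentials in a scale-invariant class containing all $V=O(\langle x\rangle^{-2-\varepsilon})$. For $V\in L^{3/2}$ they are bounded when $6/5<p<6$, and this range is sharp up to its endpoints. For potentials in the global Kato class they can be unbounded for every $p\ne2$. In every dimension $n\ge4$ we prove boundedness on all $L^p$, and hence the $L^1\to L^\infty$ dispersive estimate, down to the Goldberg–Visan threshold of $(n-3)/2$ derivatives. The positive results assume that zero energy is regular.

## 1. Introduction

Let $H=-\Delta+V$ on $\mathbb R^n$, $n\ge3$, with $V$ real. The wave operators $W_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH}e^{it\Delta}$ satisfy
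$$m(H)P_c=W_\pm\, m(-\Delta)\,W_\pm^*,$$
where $P_c$ is the projection on the continuous spectrum. Thus $L^p$ bounds for $W_\pm$ transfer dispersive, Strichartz and multiplier estimates from $-\Delta$ to $H$ all at once.

We say that *zero is regular* if $Hu=0$ has no nonzero solution in $\dot H^1$. This is the usual condition that zero is neither an eigenvalue nor a resonance.

### Known results

**Dimension three.** Beceanu and Goldberg [BG1, BG2] proved dispersive estimates for the Schrödinger and wave equations in the scale-invariant class $\mathcal K_0$. This is the closure of the bounded compactly supported functions in the norm
$$\|V\|_{\mathcal K}=\sup_y\int\frac{|V(x)|}{|x-y|}\,dx.$$

The theory of wave operators has not reached this scaling for large potentials. Yajima [Y1] proved boundedness for $1\le p\le\infty$ when $|V|\lesssim\langle x\rangle^{-5-\varepsilon}$. Beceanu [Be] stated the result for the critical class
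$$\dot B^{1/2}=\Big\{V:\ \sum_{k\in\mathbb Z}2^{k/2}\|V\|_{L^2(|x|\sim2^k)}<\infty\Big\}.$$
Beceanu and Schlag [BS1] report that [Be] is not entirely accurate. Their corrected theorem requires $\langle x\rangle^{1+\varepsilon}V\in L^2$, which corresponds to decay $\langle x\rangle^{-5/2-\varepsilon}$. In [BS2] they treat small potentials in a scale-invariant norm involving half a derivative on planes, and leave $\dot B^{1/2}$ open. To my knowledge these are the best results to date; see the recent account in [CMY].

**Dimensions $n\ge4$.** Here smoothness is necessary. Goldberg and Visan [GV] showed that
$$\|e^{-itH}P_c\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}\tag{1.1}$$
can fail for compactly supported $V\in C^\alpha$ whenever $\alpha<(n-3)/2$; see also [EGG].

Sufficiency at this threshold was known only in low dimensions: for $n=4,5$ with $\alpha>(n-3)/2$ [CCV], and for $n=5,7$ with $\alpha=(n-3)/2$ [EG]. The wave equation is treated for $4\le n\le7$ in [CV].

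In general dimension, (1.1) was proved in [JSS] assuming $\hat V\in L^1$. Boundedness of $W_\pm$ is known when a weighted version of $V$ has Fourier transform in $L^{(n-1)/(n-2)}$ [Y1, Y2, FY]. In the Hölder or Sobolev scale, that condition requires more than $\frac{n}{n-1}\cdot\frac{n-3}2$ derivatives.

### New results

For $3/2<q\le2$, a *$q$-atom* is a function $a$ supported in a ball of radius $r$ in $\mathbb R^3$, with $\|a\|_q\le r^{3/q-2}$. Let $\mathcal A_q$ be the space of sums $\sum c_ja_j$ of $q$-atoms, with norm $\inf\sum|c_j|$. Put $\mathcal A=\mathcal A_2$; an *atom* means a $2$-atom.

These Banach lattices are invariant under translations and under $V\mapsto\lambda^2V(\lambda\,\cdot)$. Hölder's inequality gives
$$\dot B^{1/2}\subset\mathcal A\subset\mathcal A_q\subset L^{3/2}\cap\mathcal K_0.$$

**Theorem 1.** *Let $n=3$, let $V\in\mathcal A$ be real, and let zero be regular. Then $W_\pm$ are bounded on $L^p$ for $1\le p\le\infty$.*

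This covers $\dot B^{1/2}$. In particular it covers $|V(x)|\le m(|x|)$ with $m$ decreasing and $\int_0^\infty r\,m(r)\,dr<\infty$.

This decay is optimal. Take $V=-\varepsilon\langle x\rangle^{-2}/\log(e+|x|)$ with $\varepsilon$ small, so that $W_\pm$ are unitary. Boundedness on $L^1$ and $L^\infty$ would make $e^{-tH}$ uniformly bounded on $L^\infty$. But $e^{-tH}1\ge\int_0^te^{\tau\Delta}|V|\,d\tau\to\infty$.

**Theorem 2.** *Let $n=3$, let $V$ be real, and let zero be regular.*

*(a) If $V\in L^{3/2}$, then $W_\pm$ are bounded on $L^p$ for $6/5<p<6$.*

*(b) If $V\in\mathcal A_q$ with $3/2<q<2$, for example if $V\in L^q$ has compact support, then $W_\pm$ are bounded on $L^p$ for $|\frac1p-\frac12|<1-\frac1q$.*

**Theorem 3.** *Let $n=3$ and $1\le q<2$. There is a nonnegative $V\in\mathcal K_0\cap L^q$, supported in the unit ball and arbitrarily small in both norms, such that $W_\pm$ are unbounded on $L^p$ whenever $|\frac1p-\frac12|>1-\frac1q$.*

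So both ranges in Theorem 2 are sharp up to their endpoints; for (a), let $q\downarrow3/2$. The local exponent $2$ in Theorem 1 cannot be lowered. The case $q=1$ shows that the class $\mathcal K_0$ of [BG2] gives no wave operator bound for any $p\ne2$.

**Theorem 4.** *Let $n\ge4$, let $V$ be real, and let zero be regular. Suppose that $\langle x\rangle^{2n+10}V$ has finite $C^\alpha(\mathbb R^n)$ norm, where $\alpha=\frac{n-3}2$ if $n$ is odd and $\alpha>\frac{n-3}2$ if $n$ is even. Then $W_\pm$ are bounded on $L^p$ for $1\le p\le\infty$. In particular (1.1) holds.*

Thus $(n-3)/2$ is the regularity threshold in every dimension.

We do not decide the endpoint exponents in Theorem 2, or the case $\alpha=(n-3)/2$ for even $n$. The decay in Theorem 4 is not optimized. Theorem 1 gives $L^p$ bounds, not the structure formula of [BS1].

### Method

In three dimensions, a spherical wave becomes square integrable in time after one scattering. A weighted energy estimate for sources near a light cone then controls the next scattering in $L^1$, uniformly over the sizes and positions of the two scatterers. The Wiener theorem of [BG2] sums all earlier scatterings. Theorem 2 follows by interpolating in the potential.

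In higher dimensions, a potential of frequency $\mu$ deflects a wave of frequency $N$ by an angle $O(\mu/N)$. This confines the kernel of each higher Born term to a small set, on which an $L^2$ estimate suffices.

## 2. Preliminaries

Write $(f,g)=\int fg$, $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, $D=-i\nabla$ and $e_\eta(x)=e^{ix\cdot\eta}$. An $L^2$-bounded operator $T$ is bounded on $L^p$ if $|(Tf,g)|\lesssim\|f\|_p\|g\|_{p'}$ for $f,g\in C_c^\infty$. Since $W_+f=\overline{W_-\bar f}$, we consider only $W=W_-$.

### 2.1. The stationary formula

For $\lambda\in\mathbb R$ let
$$G(\lambda)=(-\Delta-(\lambda+i0)^2)^{-1},\qquad E(\lambda)=\frac{\lambda}{\pi i}\big(G(\lambda)-G(-\lambda)\big).$$
Then $m(|D|)=\int_0^\infty m(\lambda)E(\lambda)\,d\lambda$. We often omit $\lambda$. The standard stationary formula [Ka, Ya] is
$$(Wf,g)=(f,g)-\int_0^\infty\big(VS_VEf,\,Gg\big)\,d\lambda,\qquad S_V(\lambda)=(I+G(\lambda)V)^{-1}.\tag{2.1}$$
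The Born terms are
$$(W_kf,g)=(-1)^k\int_0^\infty\big((VG)^{k-1}VEf,\,Gg\big)\,d\lambda.\tag{2.2}$$

For real $V$ and small real $\varepsilon$, the wave operator of $\varepsilon V$ is the isometry $I+\sum\varepsilon^kW_k$. Hence
$$W_k=-W_k^*-\sum_{0<j<k}W_j^*W_{k-j}.\tag{2.3}$$
By induction, if $W_1,\dots,W_k$ are bounded on $L^\infty$, they are also bounded on $L^1$.

### 2.2. The first Born term

Let $B_Uf=(2\pi)^{-n}\int G(|\eta|)(Ue_\eta)\hat f(\eta)\,d\eta$, so that $W_1=-B_V$. The next lemma is essentially due to Yajima [Y1]; see also [BS1].

**Lemma 5.** *For $U\in C_c^\infty(\mathbb R^n)$, the kernel $h_U$ of $B_U$ is given, for $\varrho>0$ and $|\omega|=1$, by*
$$h_U(x,x+\varrho\omega)=\varrho^{1-n}L_U\big(x\cdot\omega+\tfrac\varrho2,\omega\big),\qquad L_U(t,\omega)=\frac{i}{2(2\pi)^n}\int_0^\infty\hat U(-\tau\omega)e^{-it\tau}\tau^{n-2}d\tau.\tag{2.4}$$
*For $1\le p\le\infty$,*
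$$\|B_U\|_{L^p\to L^p}\lesssim\|\langle x\rangle U\|_{H^{(n-3)/2}}.\tag{2.5}$$
*If $n=3$, then also*
$$\Big\|\nabla_\xi\int\frac{U(w)}{|w|}e^{i(|\xi||w|-\xi\cdot w)}dw\Big\|_{L^2_\xi}\lesssim\|U\|_2.\tag{2.6}$$

*Proof.* Using $(|k|^2+2k\cdot\eta-i0)^{-1}=i\int_0^\infty e^{-it(|k|^2+2k\cdot\eta)}dt$, we obtain the absolutely convergent integral
$$B_Uf(x)=\frac i{(2\pi)^n}\int\!\!\int_0^\infty\hat U(k)e^{ik\cdot x-it|k|^2}f(x-2tk)\,dt\,dk.$$
The substitution $k=-\tau\omega$, $\varrho=2t\tau$ gives (2.4). Equivalently,
$$B_Uf(x)=2\int_{S^{n-1}}\int_{t>x\cdot\omega}L_U(t,\omega)\,f\big(x+2(t-x\cdot\omega)\omega\big)\,dt\,d\omega.$$
The argument of $f$ is a reflection of $x$, so $\|B_U\|_{L^p\to L^p}\le2\|L_U\|_1$.

By Plancherel, $\|L_U\|_2=c\||D|^{(n-3)/2}U\|_2$. One integration by parts in $\tau$, with Hardy's inequality near $\xi=0$, bounds $\|tL_U\|_2$ by the right side of (2.5). Cauchy–Schwarz proves (2.5).

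For $n=3$, the integral in (2.6) is the Fourier transform of $4\pi h_U(0,\cdot)$, and $\||y|h_U(0,y)\|_2\lesssim\|L_U\|_2$. ∎

Both estimates extend by density. For $n=3$, scaling and translation turn (2.5) into $\|W_1\|_{L^p\to L^p}\lesssim\|V\|_{\mathcal A}$.

### 2.3. Complex potentials in three dimensions

Until Section 7 we take $n=3$. Let $\mathcal F$ and $Y$ be the Banach spaces with norms
$$\|V\|_{\mathcal F}=\sup_{\|\nabla\phi\|_2\le1}\int|V||\phi|^2,\qquad \|u\|_Y=\sup_{\|U\|_{\mathcal F}\le1}\big\||U|^{1/2}u\big\|_2.$$
Then $\|V\|_{\mathcal F}\lesssim\|V\|_{3/2}$, $\|V\|_{\mathcal F}\le\|V\|_{\mathcal K}/4\pi$, and $\dot H^1\subset Y\subset L^6$.

The free resolvent kernel is dominated by that of $G(0)$. This fact and Kato's smoothing theorem [Ka] give
$$\big\||U|^{1/2}G(\lambda)|V|^{1/2}\big\|_{L^2\to L^2}\le\|U\|_{\mathcal F}^{1/2}\|V\|_{\mathcal F}^{1/2},\tag{2.7}$$
$$\int_{\mathbb R}\big\||V|^{1/2}G(\lambda)f\big\|_2^2\,|\lambda|\,d\lambda\lesssim\|V\|_{\mathcal F}\|f\|_2^2.\tag{2.8}$$
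In particular,
$$\|GVu\|_Y\le\|V\|_{\mathcal F}^{1/2}\big\||V|^{1/2}u\big\|_2\le\|V\|_{\mathcal F}\|u\|_Y.\tag{2.9}$$

Call a complex $V\in\mathcal F$ *admissible* if $S_V(\lambda)$ exists on $Y$ for all real $\lambda$ and $C_V=\sup_\lambda\|S_V(\lambda)\|<\infty$. By (2.9) this condition is open in $\mathcal F$, with $C_V$ locally bounded. For admissible $V$, define $W(V)$ by (2.1).

**Lemma 6.** *The operator $W(V)$ is bounded on $L^2$, with a bound depending only on $\|V\|_{\mathcal F}$ and $C_V$. If $V_j,V$ are admissible, $V_j\to V$ a.e., $|V_j|\le U\in\mathcal F$ and $\sup_j C_{V_j}<\infty$, then $W(V_j)\to W(V)$ weakly.*

*Proof.* Since $S_V=I-S_VGV$, (2.9) bounds the integrand in (2.1) by
$$(1+C_V\|V\|_{\mathcal F})\,\big\||V|^{1/2}Ef\big\|_2\,\big\||V|^{1/2}Gg\big\|_2.$$
Now apply (2.8). For the second claim, (2.9) shows that $GV_j\to GV$ strongly on $Y$. Hence $S_{V_j}\to S_V$ strongly, and dominated convergence applies. ∎

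We use the following known facts. If $V\in L^{3/2}$ is real and zero is regular, the resolvent $R_V$ of $H$ is uniformly bounded from $L^{6/5}$ to $L^6$ near $[0,\infty)$, boundary values included ([Mi, §1.1], which uses [IJ]). So $S_V=I-R_VV$ is uniformly bounded on $L^6$. The identity $S_V=I-GVS_V$ and (2.9) then show that $V$ is admissible.

For these $V$, and for real $V$ with $\|V\|_{\mathcal F}<1$, the theory of smooth perturbations [Ka, Ya] gives existence and completeness of the wave operators, together with (2.1).

## 3. Double scattering

For $F\in L^1(\mathbb R^{1+3})$ define
$$\mathcal QF=\int e^{it|D|}F(t,\cdot)\,dt,\qquad\text{that is,}\qquad \widehat{\mathcal QF}(\xi)=\iint e^{i(t|\xi|-w\cdot\xi)}F(t,w)\,dw\,dt.$$

**Lemma 7 (sources near a cone).** *Let $c\in\mathbb R^3$, $d=|c|$, $r,\delta\in(0,d]$ and $\rho\in\mathbb R$. Suppose $F\in L^2$ is supported where $|w-c|\le r$ and $|t-\rho-|w||\le\delta$. Then*
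$$\|\mathcal QF\|_1\lesssim r^{1/2}\big(|\rho|d^{1/2}+d\delta^{1/2}\big)\|F\|_2.$$

*Proof.* For $\delta\le r$ we prove the stronger bound
$$\|\mathcal QF\|_1\lesssim\big(r|\rho|+d(r\delta)^{1/2}\big)\|F\|_2.\tag{3.1}$$
If $\delta>r$, cut the support into $O(\delta/r)$ layers of thickness $r$ in $t-|w|$. Then (3.1) and Cauchy–Schwarz give the bound $(r\delta)^{1/2}(|\rho|+d)\|F\|_2$, which suffices.

So let $\delta\le r$ and $\|F\|_2=1$. Put $\kappa=|\rho|+d\delta/r$ and $\tau=t-|w|$.

*Step 1: a weighted $L^2$ bound.* The time support of $F$ has length at most $4r$, so $\|\mathcal QF\|_2\lesssim r^{1/2}$. Write
$$\widehat{\mathcal QF}(\xi)=\int_{|\tau-\rho|\le\delta}e^{i\tau|\xi|}\int F(\tau+|w|,w)e^{i(|\xi||w|-\xi\cdot w)}dw\,d\tau.$$
When $\nabla_\xi$ falls on $e^{i\tau|\xi|}$, the result has norm $\lesssim\|\mathcal Q(\tau F)\|_2\lesssim(|\rho|+\delta)r^{1/2}$. When it falls on the inner integral, (2.6) and Cauchy–Schwarz in $\tau$ give $O(d\delta^{1/2})$. Therefore
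$$\|(|x|+\kappa)\mathcal QF\|_2\lesssim|\rho|r^{1/2}+d\delta^{1/2}.\tag{3.2}$$

*Step 2: the main region.* Let $\Theta(x)=|x|^2-2x\cdot c-\rho^2-2\rho d$. Since $|x-w|^2-t^2=|x|^2-2x\cdot w-\tau^2-2\tau|w|$, on the support of $F$ we have
$$\big||x-w|^2-t^2-\Theta(x)\big|\le2r|x|+4r|\rho|+5d\delta\le5r(|x|+\kappa).\tag{3.3}$$
Set
$$Z=\{x:\ ||x|-|\rho||\le10d\},\qquad\Sigma=\{x\in Z:\ |\Theta(x)|\le10r(|x|+\kappa)\}.$$
On the sphere $|x|=\varrho$, the image of area measure under $\Theta$ has density at most $\pi\varrho/d$. On $Z$, the radius $\varrho$ ranges over an interval of length at most $20d$. Hence
$$\int_\Sigma(|x|+\kappa)^{-2}dx\lesssim r,\qquad\int_{Z\setminus\Sigma}\Theta^{-2}dx\lesssim r^{-1}.\tag{3.4}$$
The first bound and (3.2) prove (3.1) for the integral over $\Sigma$.

*Step 3: the complement.* Away from $|x-w|=|t|$, the kernel of $e^{it|D|}$ is $-it\,\pi^{-2}(|x-w|^2-t^2)^{-2}$. On $Z\setminus\Sigma$ we estimate it using (3.3) and (3.4). Outside $Z$ we have $||x-w|-|t||\ge d$, and the integral of $(|x-w|^2-t^2)^{-2}$ over that region is $O(1/d)$. Thus
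$$\|\mathcal QF\|_{L^1(\Sigma^c)}\lesssim\frac{|\rho|+d}r\|F\|_1\lesssim(|\rho|+d)(r\delta)^{1/2}.$$
This completes the proof of (3.1). ∎

A *cube atom* is a function $a\ge0$ supported in a dyadic cube $P$ of side $\ell(P)$, with $\|a\|_2\le\ell(P)^{-1/2}$. Define
$$\Lambda_V(z)=\big\|\,V/|\cdot-z|\,\big\|_{\mathcal A}.$$

**Lemma 8 (Whitney decompositions).** *Let $U,V\in\mathcal A$ and $z\in\mathbb R^3$.*

*(a) We have $|U|\le\sum c_jb_j$ a.e., where $c_j\ge0$, $\sum c_j\lesssim\|U\|_{\mathcal A}$, and the $b_j$ are cube atoms on cubes $P_j'$ with $\operatorname{dist}(z,P_j')\ge4\ell(P_j')$.*

*(b) We have $|V(w)U(v)|\le\sum c_ja_j(w)b_j(v)$ a.e., where $c_j\ge0$ and $\sum c_j\lesssim\|V\|_{\mathcal A}\|U\|_{\mathcal A}$. Here $b_j$ is as in (a), and $a_j$ is a cube atom on a cube $P_j$ with $\operatorname{dist}(P_j,P_j')\ge4\max(\ell(P_j),\ell(P_j'))$.*

*(c) $\int|U|\Lambda_V\lesssim\|U\|_{\mathcal A}\|V\|_{\mathcal A}$.*

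*Proof.* It suffices to treat cube atoms $V=a$ and $U=b$, on cubes $Q,Q'$ of sides $r,r'$.

(a) Take the maximal dyadic subcubes $P'\subset Q'$ satisfying the distance condition. There are $O(1)$ of each size, so $\sum\ell(P')^{1/2}\|b\|_{L^2(P')}\lesssim1$.

(b) We first separate the two atoms, assuming by symmetry that $r'\le r$. For dyadic $\ell\le r$, partition $Q\times Q'$ into products $P\times P'$ with sides $\ell$ and $\min(\ell,r')$. These partitions are nested. Select the maximal products with $\operatorname{dist}(P,P')\ge4\ell$. They cover $Q\times Q'$ off the diagonal.

By maximality, at a given level each cube occurs in $O(1)$ selected products. Cauchy–Schwarz therefore bounds the sum of the coefficients by a constant times
$$\sum_{\ell\le r}(\ell r')^{1/2}\|a\|_2\|b\|_2\lesssim1.$$
Now subdivide the cubes in the $v$ variable as in (a). This preserves the separation.

(c) Let $c$ be the centre of $Q$. If $|z-c|\ge2r$, then $\Lambda_a(z)\lesssim|z-c|^{-1}$, and we use $\|b\|_{\mathcal K}\lesssim1$. Otherwise, summing over dyadic $\ell$,
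$$\Lambda_a(z)\lesssim\sum_{\ell\le4r}\ell^{-1/2}\|a\|_{L^2(B(z,\ell))}.$$
Moreover,
$$\int b(z)\|a\|_{L^2(B(z,\ell))}dz\lesssim\min\big(\|b\|_1,\ \ell^{3/2}\|b\|_2\big)\|a\|_2\lesssim\ell\,r^{-1/2}.$$
The resulting sum over $\ell$ is $O(1)$. ∎

Let $\mathcal G$ be the retarded solution operator of the wave equation:
$$\mathcal GF(t,x)=\int\frac{F(t-|x-y|,y)}{4\pi|x-y|}\,dy.$$
Then $\mathcal GU\mathcal GF(t,w)=\iint k_U(t-\rho,w,z)F(\rho,z)\,d\rho\,dz$, where
$$k_U(t,w,z)=\int\frac{U(v)\,\delta_0(t-R_1-R_2)}{16\pi^2R_1R_2}\,dv,\qquad R_1=|v-z|,\quad R_2=|v-w|.$$
In bipolar coordinates,
$$dv=\frac{R_1R_2}{|w-z|}\,dR_1\,dR_2\,d\varphi.\tag{3.5}$$
Since $|R_1-R_2|\le|w-z|$, this gives $|k_U|\lesssim\|U\|_\infty$.

**Proposition 9.** *Let $V$ be bounded with compact support. If $|F(t,w)|\le|V(w)|\,k_{|V|}(t-\rho,w,z)$, then*
$$\|\mathcal QF\|_1\lesssim\|V\|_{\mathcal A}\big(\|V\|_{\mathcal A}+|\rho|\Lambda_V(z)\big).$$

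*Proof.* Take $z=0$. Apply Lemma 8(b) to $V$ and $U(v)=(1+|\rho|/|v|)|V(v)|$, and split $F$ in proportion to the resulting majorants. It is then enough to prove the following claim.

Let $a,b\ge0$ be atoms on $B(c,r)$ and $B(c',r')$, with
$$d:=|c-c'|\ge4\max(r,r'),\qquad d':=|c'|\ge4r'.$$
If $|F(t,w)|\le a(w)k_b(t-\rho,w,0)$, then $\|\mathcal QF\|_1\lesssim1+|\rho|/d'$.

Fix $w\in B(c,r)$ and put $m=\min(d,d')$. On $B(c',r')$ we have $R_1\sim d'$, $R_2\sim d$ and
$$|\nabla_v(R_1-R_2)|\le\frac{2|w|}{\max(R_1,R_2)}.$$
So on the part of this ball where $R_1+R_2=t$, the variable $R_1$ lies in an interval of length $O(r'|w|/\max(d,d'))$. By (3.5),
$$\int_{B(c',r')}\delta_0(t-R_1-R_2)\,dv\lesssim r'm.$$
Cauchy–Schwarz gives
$$\int k_b(t,w,0)^2\,dt\lesssim\frac{r'm}{(dd')^2}\|b\|_2^2\le\frac m{(dd')^2}.$$
Hence $\|F\|_2\lesssim r^{-1/2}m^{1/2}/(dd')$.

The function $F$ is supported where $|t-\rho-d'-|w-c'||\le2r'$. Lemma 7, with the origin moved to $c'$, yields
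$$\|\mathcal QF\|_1\lesssim\frac{m^{1/2}}{dd'}\Big((|\rho|+d')d^{1/2}+d\,(r')^{1/2}\Big)\lesssim1+\frac{|\rho|}{d'}.\qquad∎$$

## 4. Proof of Theorem 1

Let $X=L^\infty_xL^1_t$. We use the Wiener theorem of Beceanu and Goldberg in the following form.

**Theorem A** ([BG2], Proposition 10, Lemmas 11–12 and the proof of Theorem 14). *Let $V\in\mathcal K_0$ be complex valued. Suppose that for every real $\lambda$, the equation $u+G(\lambda)Vu=0$ has no nonzero solution in $L^{3,\infty}\cap L^\infty$. Then $I+V\mathcal G$ is invertible on $L^1(\mathbb R^{1+3})$, and $I+\mathcal GV$ is invertible on $X$.*

In [BG2] the potential is real, but this is used only to deduce the stated hypothesis from spectral assumptions. The compactness of $VG(\lambda)$, the regularity of its null vectors, and conditions C1 and C2 there do not use it. The inverse is constructed in an algebra of kernels which act on $L^1$ and whose transposes act on $X$.

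Theorem 1 is a special case of the next statement.

**Proposition 10.** *The operators $W(V)$ are bounded on $L^1$ and $L^\infty$, uniformly for $V$ in any compact subset of $\mathcal A$ consisting of admissible potentials.*

*Proof.* By (2.9), any $L^6$ solution of $u+GVu=0$ lies in $Y$, so it vanishes. Thus Theorem A applies. Inversion is continuous, so the two inverses are bounded by a constant $A$ on a neighbourhood of the compact set.

Dominated convergence holds in $\mathcal A$, as one sees atom by atom. In particular $V1_{\{|x|\le j,\,|V|\le j\}}\to V$ in $\mathcal A$. By Lemma 6 we may therefore assume that $V$ is bounded with compact support, provided our bounds depend only on $A$ and $\|V\|_{\mathcal A}$.

*Step 1: the perturbed wave.* For $\phi\in C_c^\infty$ put
$$u_0=\chi(t)\frac{\sin t|D|}{|D|}\phi,\qquad u=(I+\mathcal GV)^{-1}u_0,$$
where $\chi=1_{t>0}$ or $\chi=1$. Write $\tilde u(\lambda)=\int e^{i\lambda t}u(t)\,dt$. Then $\tilde u=S_V\tilde u_0$, and $\tilde u_0$ equals $G(\lambda)\phi$ or $(G(\lambda)-G(-\lambda))\phi$, respectively.

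Kirchhoff's formula gives $\|Vu_0\|_1+\|tu_0\|_X\lesssim\|\phi\|_1$. Since $(I+V\mathcal G)Vu=Vu_0$, we get $\|Vu\|_1\lesssim\|\phi\|_1$.

For $m(t)=\min(|t|,j)$ we have $\|[m,\mathcal G]F\|_X\le\|F\|_1/4\pi$, and
$$(I+\mathcal GV)(mu)=mu_0-[m,\mathcal G]Vu.$$
Letting $j\to\infty$ gives $\|tu\|_X\lesssim\|\phi\|_1$. By Lemma 8(c),
$$\iint\big(1+|\rho|\Lambda_V(z)\big)\big(|Vu|+|Vu_0|\big)(\rho,z)\,d\rho\,dz\lesssim\|\phi\|_1.\tag{4.1}$$

Set
$$F_2=V\mathcal GVu=Vu_0-Vu,\qquad F_3=V\mathcal GF_2=V\mathcal GV\mathcal G(Vu).$$
Proposition 9, Minkowski's inequality and (4.1) give
$$\|\mathcal QF_3\|_1+\|\mathcal Q(1_{t<0}F_3)\|_1\lesssim\|\phi\|_1.\tag{4.2}$$

*Step 2: the $L^\infty$ bound.* Write $W(V)=I+W_1+W_2+W'$, where
$$(W'f,g)=-\int_0^\infty(VGVGVS_VEf,\,Gg)\,d\lambda.$$
The term $W_1$ was bounded on all $L^p$ in §2.2. Take $\phi=g$ and $\chi=1_{t>0}$. The operator $VGVGVS_V$ is symmetric for the bilinear pairing, so
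$$(W'f,g)=-(f,\mathcal QF_3),\qquad(W_2f,g)=\big(f,\mathcal Q(V\mathcal GVu_0)\big).$$
Both are $O(\|f\|_\infty\|g\|_1)$. For the first use (4.2), and for the second use Proposition 9 with $\rho=0$.

*Step 3: the $L^1$ bound.* For real $V$, (2.3) now bounds $W_2$ on $L^1$. Since $W_2$ is quadratic in $V$, polarization gives the same bound for complex $V$.

For $W'$ take $\phi=f$ and $\chi=1$. Let $P_t(x)=\big(4\pi|x|(|x|+t)^2\big)^{-1}$. As an Abel limit,
$$\int_0^\infty e^{i\lambda t}\lambda G(\lambda)g\,d\lambda=\pi i\,1_{t<0}\,e^{it|D|}g-P_{|t|}*g.$$
For $t>0$ this follows by integrating the kernel of $G(\lambda)$. For $t<0$, first write $\lambda G(\lambda)=\pi iE(\lambda)+\lambda G(-\lambda)$.

The function $F_3$ is bounded, integrable and compactly supported in space, while $P_{|t|}*|g|$ has at most a logarithmic singularity at $t=0$. Dominated convergence therefore gives
$$(W'f,g)=-\big(\mathcal Q(1_{t<0}F_3),g\big)+\frac1{\pi i}\int\big(F_3(t),P_{|t|}*g\big)\,dt.\tag{4.3}$$
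The first term is controlled by (4.2).

Since $\tilde u_0(0)=0$, we have $\int F_2(\rho,z)\,d\rho=0$. With $R=|w-z|$, the integral in (4.3) thus equals
$$\iiint F_2(\rho,z)\frac{V(w)}{4\pi R}\big((P_{|R+\rho|}-P_R)*g\big)(w)\,dw\,d\rho\,dz.$$
Direct integration gives
$$\|P_{|R+\rho|}-P_R\|_1=\Big|\log\frac{|R+\rho|}R\Big|\le\frac{|\rho|}R+4\Big(\frac R{|R+\rho|}\Big)^{1/4}.$$
The two resulting integrals in $w$ satisfy
$$\int\frac{|V|}{R^2}\,dw\le\|V/R\|_{\mathcal K}\lesssim\Lambda_V(z),\qquad\int\frac{|V|\,dw}{R^{3/4}|R+\rho|^{1/4}}\lesssim\|V\|_{\mathcal A}.$$
For the second, Lemma 8(a) reduces matters to an atom on a cube $P$ of side $r$ on which $R\ge r$. There we use Cauchy–Schwarz and $\int_P|R+\rho|^{-1/2}dw\lesssim r^{5/2}$.

By (4.1), the integral in (4.3) is $O(\|f\|_1\|g\|_\infty)$. ∎

## 5. Proof of Theorem 2

**Lemma 11.** *Suppose either that $V\in L^{3/2}$ and $0<\theta<2/3$, or that $V\in\mathcal A_q$, $3/2<q<2$ and $2/3\le\theta<2-2/q$. Then $|V|\le U_0^{1-\theta}U_1^\theta$ for some nonnegative $U_0\in\mathcal F$ and $U_1\in\mathcal A$.*

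*Proof.* For a set $S$, let $\mathcal H(S)$ be the infimum of $\sum r_j$ over covers of $S$ by balls of radii $r_j$. We use two facts.

The first is
$$\|h\phi\|_{\mathcal A}\lesssim\|h\|_2\Big(\int_0^\infty\mathcal H(\{\phi>t\})\,t\,dt\Big)^{1/2}\qquad(\phi\ge0).\tag{5.1}$$
To see this, partition each set $\{2^k<\phi\le2^{k+1}\}$ into sets $S_{jk}$ lying in the balls of a nearly optimal cover. Then $\|h\phi\|_{\mathcal A}\lesssim\sum2^kr_{jk}^{1/2}\|h\|_{L^2(S_{jk})}$, and Cauchy–Schwarz applies.

The second is an inequality of Adams (see [Ad]). If $1<a<3/2$, $m=a/(3-2a)$ and $g\ge0$, then
$$\int_0^\infty\mathcal H(\{G(0)g>t\})\,t^{m-1}dt\lesssim\|g\|_a^m.\tag{5.2}$$
We recall a proof. Let $\|g\|_a=1$ and $\Phi(x)=\sup_rr^{-1}\int_{B(x,r)}g^a$. By Hölder's inequality,
$$G(0)g\lesssim\sum_{r\text{ dyadic}}r^{2-3/a}\min(r\Phi,1)^{1/a}\lesssim\Phi^{1/m}.$$
Vitali's lemma gives $\mathcal H(\{\Phi>t\})\lesssim1/t$. This is the weak form of (5.2), for every such $a$. Since $m>a$, Marcinkiewicz interpolation gives the strong form. Its proof uses only the monotonicity and subadditivity of $\mathcal H$.

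Now we prove the lemma. In the first case put $q=3/2$ and normalize $\|V\|_q=1$. In the second case, Hölder's inequality for series and scaling reduce us to a uniform bound for $V$ supported in the unit ball with $\|V\|_q=1$. Define
$$\nu=\frac{1-q\theta/2}{1-\theta},\qquad g=|V|^\nu,\qquad\phi=1_{\{V\ne0\}}(G(0)g)^{(1-\theta)/\theta},$$
$$U_0=\frac g{G(0)g},\qquad U_1=|V|^{q/2}\phi.$$
Then $|V|=U_0^{1-\theta}U_1^\theta$. Schur's test for $U_0^{1/2}G(0)U_0^{1/2}$, with test function $U_0^{1/2}G(0)g$, gives $\|U_0\|_{\mathcal F}\le1$. It remains to bound the integral in (5.1).

In the first case, $a=q/\nu$ lies in $(1,3/2)$ and $m=2(1-\theta)/\theta$. So (5.2) is exactly the required bound.

In the second case $q/\nu>1$, so $\|g\|_a\lesssim1$ for some $a\in(1,3/2)$. The corresponding exponent satisfies $m>1\ge2(1-\theta)/\theta$. Hence $\mathcal H(\{\phi>t\})\lesssim\min(1,t^{-b})$ for some $b>2$, which suffices. ∎

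*Proof of Theorem 2.* Fix $\theta,U_0,U_1$ as in Lemma 11, and let $\varepsilon>0$. After multiplying $U_0$ and $U_1$ by compensating constants, we may assume $\|U_0\|_{\mathcal F}\le\varepsilon$. Then choose $Z=\{|x|\le j,\ |V|\le j\}$ with $j$ so large that $\|U_11_{Z^c}\|_{\mathcal A}\le\varepsilon$. Put
$$Z_k=\{x\notin Z:\ V\ne0,\ 2^k<U_1/U_0\le2^{k+1}\},\qquad V_\zeta=V1_Z+\sum_{k\in\mathbb Z}2^{k(\zeta-\theta)}V1_{Z_k}.$$
Then $V_\theta=V$. For $0\le\operatorname{Re}\zeta\le1$,
$$|V_\zeta-V1_Z|\le2U_0^{1-\operatorname{Re}\zeta}U_1^{\operatorname{Re}\zeta}1_{Z^c}\le2(U_0+U_11_{Z^c}).$$
So $\|V_\zeta-V\|_{\mathcal F}\lesssim\varepsilon$. For small $\varepsilon$, all $V_\zeta$ are admissible with uniform bounds.

By Lemma 6, $W(V_\zeta)$ is uniformly bounded on $L^2$ and weakly continuous on the closed strip. It is analytic in the interior, because Cauchy's estimates make $\zeta\mapsto V_\zeta$ analytic with values in $\mathcal F$.

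The curve $\tau\mapsto V_{1+i\tau}$ is periodic, and it is continuous in $\mathcal A$ by dominated convergence. Its range is therefore compact. Proposition 10 gives uniform $L^1$ and $L^\infty$ bounds on the line $\operatorname{Re}\zeta=1$.

Stein's interpolation theorem now shows that $W(V)$ is bounded on $L^p$ for $|\frac1p-\frac12|\le\theta/2$. Let $\theta$ increase to its upper limit. ∎

## 6. Proof of Theorem 3

As in [GV, EGG], the obstruction lies in the first Born term. Here it comes from a row of small scatterers, tested on a circle around their axis.

Fix $0<\varepsilon_0\le1$ and use the norm $\|V\|_q+\|V\|_{\mathcal K}$. Let $\mathcal Z$ be the closure of the set of nonnegative $V\in C_c^\infty(B(0,1))$ of norm less than $\varepsilon_0$. On $\mathcal Z$ the Born series converges uniformly in the $L^2$ operator norm. Hence the sets $\{V\in\mathcal Z:\|W(V)\|_{L^p\to L^p}\le j\}$ are closed.

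We show that they have empty interior when $|\frac1p-\frac12|>1-\frac1q$. Baire's theorem, applied to rational $1/p$, and interpolation with $L^2$ then prove the theorem.

Fix a smooth $V_0\in\mathcal Z$ of norm less than $\varepsilon_0$. It suffices to find nonnegative $U\in C_c^\infty(B(0,1))$ tending to zero, with $\|W(V_0+U)-W(V_0)\|_{L^p\to L^p}\to\infty$.

*Step 1: the potential.* Take a smooth $\phi\ge0$ on $[0,\infty)$, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. For small $\delta$ put
$$\varepsilon=\delta^{2-2/q}|\log\delta|^{-3},\qquad U=\varepsilon\delta^{-2}\sum_{0\le j\le1/(60\delta)}\phi\Big(\frac{|x-z_j|}\delta\Big),\qquad z_j=(0,0,30j\delta).$$
Then $\|U\|_q\lesssim|\log\delta|^{-3}$ and $\|U\|_{\mathcal K}\lesssim\varepsilon|\log\delta|$. Both tend to zero.

*Step 2: the first Born term.* For real $U$, (2.4) gives $\operatorname{Re}L_U=-(16\pi^2)^{-1}\partial_t\int_{x\cdot\omega=t}U$. Therefore
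$$\operatorname{Re}h_U(x,y)=\frac{\varepsilon\delta^{-2}}{8\pi|x-y|^2}\sum_js_j\,\phi\Big(\frac{|s_j|}\delta\Big),\qquad s_j=\frac{|y-z_j|^2-|x-z_j|^2}{2|x-y|}.\tag{6.1}$$
Let $\Gamma=\{|y|=2,\ y_3=0\}$ and $\zeta(x)=(|x|^2-4)/(2x_3)$. Set
$$\Omega=\{x:\ 1\le x_3\le\tfrac32,\ \ \delta\le30j\delta-\zeta(x)\le2\delta\text{ for some }j\}.$$
After integrating out the angle, $dx=2\pi x_3\,d\zeta\,dx_3$. So $|\Omega|\sim1$.

For $x\in\Omega$ and $y\in\Gamma$,
$$s_j=\frac{x_3}{|x-y|}\big(30j\delta-\zeta(x)\big),\qquad\frac15\le\frac{x_3}{|x-y|}\le1.$$
Thus one $s_j$ lies in $[\delta/5,2\delta]$, and all others exceed $5\delta$ in modulus. It follows that $\operatorname{Re}h_U(x,y)\gtrsim\varepsilon/\delta$ for all $y$ within $c\delta$ of $\Gamma$, where $c$ is a small constant.

Let $f$ be the indicator of this neighbourhood of $\Gamma$, and let $g=1_\Omega$. Then $\|f\|_p\sim\delta^{2/p}$ and $\|g\|_p\sim1$. Since (6.1) is antisymmetric,
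$$|(B_Uf,g)|\gtrsim\varepsilon\delta,\qquad|(B_Ug,f)|\gtrsim\varepsilon\delta.\tag{6.2}$$

*Step 3: the other terms.* Expand $W(V_0+U)-W(V_0)+B_U$ by (2.2). It is a sum over words $(V_1,\dots,V_k)$ in the letters $V_0,U$, with $k\ge2$ and at least one $U$. Put
$$N(V,h)=\|V\|_{\mathcal F}^{-1/2}\max_\pm\big\||V|^{1/2}G(\pm\lambda)h\big\|_2.$$
By (2.7), a word applied to $h$ and paired with $h'$ contributes at most
$$\prod_i\|V_i\|_{\mathcal F}\int_0^\infty N(V_1,h')N(V_k,h)\,\lambda\,d\lambda.$$
We take $\{h,h'\}=\{f,g\}$. By (2.8), the words containing at least two $U$'s contribute $O(\|U\|_{\mathcal F}^2\,\delta)=o(\varepsilon\delta)$ in total.

A word with exactly one $U$ begins or ends with $V_0$. We split its integral at $\lambda_0=\delta^{-2/3}$.

On the unit ball, $|G(\lambda)f|\lesssim\|f\|_1\sim\delta\|f\|_2$. Also $\|V_i\|_1\lesssim\|V_i\|_{\mathcal F}$. Hence
$$\int_0^{\lambda_0}N(V_i,f)^2\lambda\,d\lambda\lesssim\lambda_0^2\delta^2\|f\|_2^2.$$
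By Plancherel and Huygens' principle,
$$\int_{\mathbb R}\|\lambda G(\lambda)h\|_{L^2(B(0,1))}^2d\lambda=2\pi\int_0^\infty\|\cos(t|D|)h\|_{L^2(B(0,1))}^2dt\lesssim\|h\|_2^2.$$
So $\int_{\lambda_0}^\infty N(V_0,h)^2\lambda\,d\lambda\lesssim_{V_0}\lambda_0^{-1}\|h\|_2^2$. Together with (2.8), these bounds show that the words with one $U$ contribute $O(\delta^{1/3}\|U\|_{\mathcal F}\,\delta)=o(\varepsilon\delta)$.

Thus (6.2) also holds with $W(V_0+U)-W(V_0)$ in place of $B_U$. Consequently
$$\|W(V_0+U)-W(V_0)\|_{L^p\to L^p}\gtrsim\varepsilon\,\delta^{-2|1/p-1/2|}\longrightarrow\infty.\qquad∎$$

## 7. Proof of Theorem 4

Put
$$s=\frac{n-3}2,\qquad M=\lfloor n/2\rfloor+1,\qquad\sigma=n+5,\qquad[U]=\|\langle x\rangle^{2\sigma}U\|_\infty.$$
Write $L^p_\sigma=\langle x\rangle^{-\sigma}L^p$ and $H^s_\sigma=\langle x\rangle^{-\sigma}H^s$. The hypothesis implies that multiplication by $V$ maps $H^s_{-\sigma}$ to $H^s_\sigma$.

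We use two standard properties of the free resolvent. The first is the high-energy estimate [Ag, JK, Mu]
$$\|\partial_\lambda^lG(\lambda)\|_{L^2_\tau\to L^2_{-\tau}}\lesssim\lambda^{-1}\qquad(\lambda\ge1,\ \tau>l+\tfrac12).\tag{7.1}$$
The second is that the kernel of $G(\lambda)$ is $r^{2-n}\kappa(\lambda r)$, where $r$ is the distance and $\kappa(t)=c\,t^{n/2-1}H^{(1)}_{n/2-1}(t)$. The expansions of the Hankel function give
$$|\kappa^{(l)}(t)|\lesssim t^{1-l}\quad(t\le1,\ l\ge1),\qquad|\partial_t^l(e^{-it}\kappa(t))|\lesssim t^{s-l}\quad(t\ge1,\ l\ge0).\tag{7.2}$$

### 7.1. Reduction to finitely many high-frequency terms

Let $G_\eta=e_{-\eta}G(|\eta|)e_\eta=(|D|^2+2\eta\cdot D-i0)^{-1}$. Say that an operator has *symbol* $m$ if it is given by $(2\pi)^{-n}\int e^{ix\cdot\eta}m(x,\eta)\hat f(\eta)\,d\eta$. By (2.1) and (2.2), the symbols of $W$, $W_k$ and $B_U$ are
$$1-G_\eta(I+VG_\eta)^{-1}V,\qquad(-G_\eta V)^k1,\qquad G_\eta U.$$

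By (7.1) and (7.2), for $|\gamma|\le M$ the norms from $L^2_\sigma$ to $L^2_{-\sigma}$ satisfy
$$\|\partial_\eta^\gamma G_\eta\|\lesssim|\eta|^{-1}\quad(|\eta|\ge1),\qquad\|\partial_\eta^\gamma G_\eta\|\lesssim1+|\eta|^{1-|\gamma|}\quad(|\eta|\le1).\tag{7.3}$$
Since $G_\eta$ commutes with $\langle D\rangle^s$, the same bounds hold from $H^s_\sigma$ to $H^s_{-\sigma}$.

The operator $VG_\eta$ is compact on $H^s_\sigma$, norm continuous in $\eta$, and small for large $\eta$. Also $I+VG_\eta$ is injective, by the Agmon–Kato theorem [Ag] for $\eta\ne0$ and by assumption for $\eta=0$. So its inverse is uniformly bounded.

Suppose that $U(\eta)=\int e^{-iy\cdot\eta}U_y\,dy$ with $\int\|U_y\|_{H^s_\sigma}dy<\infty$. The operator with symbol $G_\eta U(\eta)$ is $f\mapsto\int B_{U_y}[f(\cdot-y)]\,dy$. By (2.5) it is bounded on every $L^p$. Superpositions of this kind go back to [Y1, BS1].

By Plancherel and Cauchy–Schwarz, such a representation exists if the $\eta$-derivatives of $U$ of order at most $M$ are square integrable. A singularity at $\eta=0$ of the type (7.3) is also allowed: apply the same criterion to the rescaled dyadic pieces of $U(\eta)-U(0)$.

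Let $\chi\in C_c^\infty$ equal $1$ for $|\eta|\le1$ and vanish for $|\eta|\ge2$. By (7.3), and since $2M>n$, the criterion applies to
$$\chi(\eta)(VG_\eta)^{k-1}V\qquad\text{and}\qquad(I+VG_\eta)^{-1}(VG_\eta)^MV.$$
Hence $W_k\chi(D)$ and $W-I-\sum_{k\le M}W_k$ are bounded on every $L^p$. So is $W_1$, by (2.5).

Put $\phi(\eta)=\chi(\eta)-\chi(2\eta)$. In view of (2.3), it remains to prove that for $2\le k\le M$ and dyadic $N\ge2$,
$$\|W_k\phi(D/N)\|_{L^\infty\to L^\infty}\lesssim N^{3/2-k}.\tag{7.4}$$

### 7.2. An $L^2$ estimate for the kernel

Let $G^{(j)}=((2\lambda)^{-1}\partial_\lambda)^jG(\lambda)$.

**Lemma 12.** *Let $a$ be smooth and supported in $1/2\le|\eta|\le2$, and let $J=j_1+\dots+j_k\le M$. Fix $x$ and set*
$$\psi(\eta)=a(\eta/N)\big(G^{(j_1)}V_1\cdots G^{(j_k)}V_ke_\eta\big)(x),\qquad\lambda=|\eta|.$$
*Then*
$$\Big\|\langle|x|-|y|\rangle\Big(1+\frac{|y|}{\langle x\rangle}\Big)^M\hat\psi(y)\Big\|_{L^2_y}\lesssim N^{\frac n2-k}\langle x\rangle^{-\frac{n-1}2}\Big(\frac{\langle x\rangle}N\Big)^J\prod_i[V_i].\tag{7.5}$$

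*Proof.* Let $A$ be the right side of (7.5). Throughout, $\lambda\sim N$, $j\le M$ and $l\le M+2$. To handle the local singularity of $G$, use the norms
$$\|F\|_\pm=\inf_{F=F_1+F_2}\Big(\|F_1\|_{L^2_{\pm\sigma}}+N^{\frac{n-1}2}\|F_2\|_{L^1_{\pm\sigma}}\Big).$$

Put $r=|x-w|$. Since $|r-|x||\le|w|$, (7.2) gives
$$\big|\partial_\lambda^l\big(e^{-i\lambda|x|}G^{(j)}(x,w)\big)\big|\lesssim\langle w\rangle^l\Big(N^{-2j}r^{2-n}1_{r\le1/N}+N^{s-j}r^{j-\frac{n-1}2}\Big).$$
Place the first term in $L^1_{-\sigma}$ and the second in $L^2_{-\sigma}$. As $2\sigma-2l\ge n+4$ and $2j-n+1\le3$, we obtain
$$\big\|\partial_\lambda^l\big(e^{-i\lambda|x|}G^{(j)}\delta_x\big)\big\|_-\lesssim N^{s-j}\langle x\rangle^{j-\frac{n-1}2}.\tag{7.6}$$
In particular $\|\partial_\lambda^lG^{(j)}\delta_x\|_-\lesssim N^{s-j}\langle x\rangle^\sigma$. Use this on the $L^1$ part of $F$, and (7.1) on the $L^2$ part, noting that $j+l\le n+4$. The result is
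$$\|\partial_\lambda^lG^{(j)}F\|_-\lesssim N^{-1-j}\|F\|_+.\tag{7.7}$$
Also $\|V_iF\|_+\le[V_i]\|F\|_-$.

Let $F_\lambda=e^{-i\lambda|x|}V_kG^{(j_k)}\cdots V_1G^{(j_1)}\delta_x$. By (7.6) and (7.7), $\|\partial_\lambda^lF_\lambda\|_+\lesssim N^{-1/2}A$. By the symmetry of the kernels,
$$\psi=e^{i|x||\eta|}b,\qquad b(\eta)=a(\eta/N)\hat F_{|\eta|}(-\eta).$$
The trace lemma and the trivial $L^1$ bound give
$$\|\hat F\|_{L^2(|\eta|=\lambda)}\lesssim\min\big(\|\langle w\rangle F\|_2,\ N^{\frac{n-1}2}\|F\|_1\big).$$
Apply this to the two parts of $w^\gamma\partial_\lambda^lF_\lambda$, for $|\gamma|+l\le M+2$, and integrate in $\lambda$. We obtain $\|b\|_{H^{M+2}}\lesssim A$.

Finally, $(\Delta_\eta+|x|^2)\psi=e^{i|x||\eta|}b_1$ with $\|b_1\|_{H^M}\lesssim\langle x\rangle A$, because the terms of order $|x|^2$ cancel. Each further derivative in $\eta$ costs at most a factor $\langle x\rangle$. Plancherel and the inequality
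$$\langle|x|-|y|\rangle\lesssim1+\frac{\big||x|^2-|y|^2\big|}{\langle x\rangle}$$
now give (7.5). ∎

### 7.3. Proof of (7.4)

Let $K(x,y)$ be the kernel of the operator with symbol $\phi(\eta/N)\,G_\eta V_1\cdots G_\eta V_k1$.

A sphere meets a ball of radius $\ell$ in area $O(\ell^{n-1})$. Hence, for all $y_0$ and $\ell>0$,
$$\int\langle|x|-|y|\rangle^{-2}\Big(1+\frac{|y-y_0|}\ell\Big)^{-2M}dy\lesssim\ell^{n-1}.\tag{7.8}$$
Take $y_0=0$ and $\ell=\langle x\rangle$. Lemma 12 and Cauchy–Schwarz give
$$\sup_x\|K(x,\cdot)\|_1\lesssim N^{\frac n2-k}\prod_i[V_i].\tag{7.9}$$

Next suppose that the $V_i$ are smooth, with $[\partial^\gamma V_i]\lesssim_\gamma\varepsilon_i\mu^{|\gamma|}$ for some $\mu\ge1$. The operators
$$G_\eta^{(j)}=e_{-\eta}G^{(j)}e_\eta=j!\,(|D|^2+2\eta\cdot D-i0)^{-j-1}$$
commute with $D$ and satisfy $\nabla_\eta G_\eta^{(j)}=-2G_\eta^{(j+1)}D$. By Leibniz' rule, an $\eta$-derivative of order $J$ of $G_\eta V_1\cdots G_\eta V_k1$ is therefore a linear combination of terms
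$$G_\eta^{(j_1)}(\partial^{\gamma_1}V_1)\cdots G_\eta^{(j_k)}(\partial^{\gamma_k}V_k)1,\qquad\sum j_i=\sum|\gamma_i|=J.$$

Multiplying $K$ by $x-y$ differentiates its symbol in $\eta$. Put $\ell=\mu\langle x\rangle/N$. By Lemma 12, each derivative on the product costs a factor $\ell$. Each derivative on $\phi(\eta/N)$ costs $1/N\le\ell$. Thus
$$\Big\|\langle|x|-|y|\rangle\Big(1+\frac{|x-y|}\ell\Big)^MK(x,y)\Big\|_{L^2_y}\lesssim N^{\frac n2-k}\langle x\rangle^{-\frac{n-1}2}\prod_i\varepsilon_i.$$
By (7.8) with $y_0=x$,
$$\sup_x\|K(x,\cdot)\|_1\lesssim\mu^{\frac{n-1}2}N^{\frac12-k}\prod_i\varepsilon_i.\tag{7.10}$$

Take an inhomogeneous Littlewood–Paley decomposition $V=\sum_{1\le\mu\le N}V_\mu+V_{>N}$. The hypothesis on $V$ gives
$$[\partial^\gamma V_\mu]\lesssim\mu^{|\gamma|-s},\qquad[V_{>N}]\lesssim N^{-s}.$$
Expand $W_k$ multilinearly. By (7.9), the terms containing $V_{>N}$ contribute $O(N^{n/2-k-s})=O(N^{3/2-k})$.

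For the remaining terms use (7.10) with $\mu=\max_i\mu_i$. Since $s>0$ and $\frac{n-1}2-s=1$, they contribute at most a constant times
$$N^{\frac12-k}\sum_{\mu_1,\dots,\mu_k\le N}\big(\max_i\mu_i\big)^{\frac{n-1}2}\prod_i\mu_i^{-s}\lesssim N^{\frac32-k}.$$

This proves (7.4), which is summable over dyadic $N$ because $k\ge2$. So $W$ is bounded on every $L^p$. The identity $e^{-itH}P_c=We^{it\Delta}W^*$ gives (1.1). ∎
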